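\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\T}{\mathbb S^1}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Irreducibility for tensor products of highest and lowest weight representations of $\Diff(\T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The group of circle diffeomorphisms acts on the state space of a two-dimensional conformal field theory through tensor products of a highest weight and a lowest weight representation. The two factors have long been classified. Much less is known about their product, which has no extremal weight vector.

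We show that the product is irreducible and determines its factors, for all values of the two weights, whenever the central charges satisfy $c+\tilde c<16$. This range contains the whole discrete series. The result follows from a local statement: the momentum density on an interval generates the same von Neumann algebra as the two chiral stress-energy tensors together. The proof combines a second moment estimate for the Loewner energy of degenerating random diffeomorphisms, holomorphic dependence in conformal welding, and a zero--one law coming from positivity of the energy.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}

Let $\Diff(\T)$ be the group of smooth orientation-preserving diffeomorphisms of the circle. Its unitary highest weight representations $U_{c,h}$ are irreducible projective representations, indexed by a central charge $c>0$ and a weight $h\ge0$. Every pair with $c\ge1$ occurs, as does a discrete series of pairs with $c<1$ \cite{GW85,KR87}. The complex conjugates $\overline{U_{c,h}}$ are the lowest weight representations. This paper is about the tensor products
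\begin{equation}\label{eq:pi}
 g\longmapsto U_{c,h}(g)\otimes\overline{U_{\tilde c,\tilde h}(g)}.
\end{equation}

In a two-dimensional conformal field theory, the two factors are generated by the chiral stress-energy tensors $T$ and $\bar T$. The product \eqref{eq:pi} describes reparametrizations of space at a fixed time, and it is generated by the momentum density $T-\bar T$ alone. Such products also arise from quasi-invariant actions of $\Diff(\T)$ on Gaussian spaces, of the kind introduced by Neretin in the 1980s \cite{Ner87,Ner96}.

The first questions about \eqref{eq:pi} are whether it is irreducible and whether it determines its factors. The usual highest weight arguments do not apply, because the generator of rotations is unbounded in both directions and has infinite-dimensional eigenspaces. The available analogies disagree. For $\mathrm{SL}_2(\R)$, the corresponding products have continuous spectrum \cite{Rep78}. For the infinite-dimensional unitary group, the product of an irreducible tensor representation with the conjugate of another is irreducible \cite{Ols90}. We answer both questions when $c+\tilde c<16$.

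\subsection{Main result}

Two projective representations are called equivalent if a unitary operator intertwines them up to phases.

\begin{thm}\label{thm:main}
Suppose that $c+\tilde c<16$. For all admissible weights $h$ and $\tilde h$, the representation $U_{c,h}\otimes\overline{U_{\tilde c,\tilde h}}$ of $\Diff(\T)$ is irreducible. If it is equivalent to $U_{c',h'}\otimes\overline{U_{\tilde c',\tilde h'}}$, with no restriction on $c'+\tilde c'$, then $(c',h',\tilde c',\tilde h')=(c,h,\tilde c,\tilde h)$.
\end{thm}

We deduce this from a stronger local theorem. An \emph{interval} is a nonempty, non-dense open arc $I\subset\T$. We write $I'$ for the interior of its complement and $\Diff_c(I)$ for the diffeomorphisms compactly supported in $I$. Put $U=U_{c,0}$, $V=\overline{U_{\tilde c,0}}$ and $\pi=U\otimes V$, and define the von Neumann algebras
\[
 \N(I)=\{\pi(g):g\in\Diff_c(I)\}'',\qquad
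 \M(I)=\{U(g)\otimes V(\tilde g):g,\tilde g\in\Diff_c(I)\}''.
\]
The second is the algebra of the two-dimensional Virasoro net for the double cone with base $I$.

\begin{thm}\label{thm:local}
If $c+\tilde c<16$, then $\N(I)=\M(I)$ for every interval $I$.
\end{thm}

We give two applications. Consider two Hilbert direct sums of spaces carrying representations \eqref{eq:pi}. An operator between them is called \emph{conformal} if it intertwines the one-parameter groups generated by $T(f)-\bar T(f)$ for all real smooth $f$. It is called \emph{topological} if it does so for $T(f)$ and $\bar T(f)$ separately. The terms come from the theory of interfaces, where non-topological interfaces generically have a singular fusion product \cite{BB08}.

\begin{cor}\label{cor:interface}
If all the summands have $c+\tilde c<16$, then every bounded conformal operator is topological.
\end{cor}

Next, let $\mathbb P$ be the law of the centered Gaussian field $\Gamma$ on $\T$ with covariance $-2\log|z-w|$, taken modulo constants. For real $Q$, the action
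\begin{equation}\label{eq:action}
 \Gamma\cdot g=\Gamma\circ g+Q\log|g'|
\end{equation}
preserves the class of $\mathbb P$. Its Koopman representation on $L^2(\mathbb P)$ is composition with \eqref{eq:action}, multiplied by the square root of the Radon--Nikodym derivative.

\begin{cor}\label{cor:lgf}
The Koopman representation of \eqref{eq:action} is irreducible for $0<Q^2<7/3$.
\end{cor}

\subsection{Key ingredients of the proof}

Let $\Omega$ be the vacuum vector. The vacuum coefficient of a diffeomorphism is determined by the Loewner energy $I^L(g)$ of its welding curve:
\[
 |\ip{\Omega}{U(g)\Omega}|=\exp\Big(-\frac c{48}I^L(g)\Big).
\]
We apply this to diffeomorphisms that blow up a segment of length about $\eps^2$ at a point $r$ to a macroscopic interval $(a,b)$. We divide $\pi(g)$ by its vacuum coefficient and average over $(a,b,r)$. The second moments of this average and of its adjoint are controlled by the kernels
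\[
 \big(|a_1-a_2|\,|b_1-b_2|\big)^{-(c+\tilde c)/16}
 \qquad\text{and}\qquad |r_1-r_2|^{-(c+\tilde c)/16}.
\]
They therefore stay bounded as $\eps\to0$ when $c+\tilde c<16$. The kernel bounds come from testing the Loewner energy against explicit configurations of charges (Proposition~\ref{prop:energy}).

We then deform the complex structure near the small segment by a Beltrami coefficient $\lambda\mu$. In the limit, the first tensor factor depends holomorphically on $\lambda$ and the second antiholomorphically. By polarization, the two factors can be deformed independently, which gives the following.

\begin{prop}\label{prop:vector}
Suppose that $c+\tilde c<16$. There are intervals $J\Subset I$ and a vector $\xi\ne0$ such that $[A,x]\xi=0$ for all $A\in\N(I)'$ and $x\in\M(J)$.
\end{prop}

The last step is a zero--one law, valid for all central charges. Together with Proposition~\ref{prop:vector}, it proves Theorem~\ref{thm:local}.

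\begin{prop}\label{prop:01}
If the conclusion of Proposition~\ref{prop:vector} holds, then $\N(I)=\M(I)$ for every interval $I$.
\end{prop}

\subsection{Comments and related literature}

The closest earlier result that we know is due to Neretin \cite[proof of Theorem~4]{Ner15}. He showed that the product of two spherical (M\"obius invariant) vectors generates an irreducible representation. This applies to \eqref{eq:pi} when $h=\tilde h=0$, for any central charges. There is no M\"obius invariant vector when $h+\tilde h>0$, and we have not found a treatment of that case, or of Theorem~\ref{thm:local}, in the literature. Our passage from the vacuum to general weights uses Weiner's local equivalence theorem \cite{Wei17}.

We do not settle the range $c+\tilde c\ge16$. The number $16$ is where our second moment bound diverges, and we do not claim that it is optimal.

The link between matrix coefficients and conformal welding is well known. Versions of Lemma~\ref{lem:coeff} appear in \cite{KY88,Pic97,Ner16,GK20}, and normalizing by the vacuum coefficient is Neretin's convention. We include a proof because the constant matters here. Averages normalized by a spherical function were used by Bader and Muchnik \cite{BM11} to prove irreducibility of boundary representations. Our second moment bound plays the same role as the $L^2$ condition for Gaussian multiplicative chaos \cite{Kah85}. The exponent $c/16$ is the weight of a twist field of order two, in the sense of \cite{DFMS87}. Proposition~\ref{prop:01} adapts a positivity argument of Borchers \cite{Bor67}, and it uses the Howe--Moore theorem in a similar way to \cite{Ner15}.

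Section~\ref{sec:prelim} relates the vacuum representation to the Loewner energy and develops the lower bounds that we need. Section~\ref{sec:moment} constructs the random diffeomorphisms and estimates their second moments. Section~\ref{sec:proof} proves the results stated above.

\section{The vacuum representation and the Loewner energy}\label{sec:prelim}

This section reduces estimates on vacuum coefficients to logarithmic potential theory on the line. Its two results are Lemma~\ref{lem:coeff} and Lemma~\ref{lem:test}.

\subsection{Preliminaries on Virasoro nets}

Inner products are linear in the second variable. The Virasoro generators satisfy $L_n^*=L_{-n}$ and
\[
 [L_m,L_n]=(m-n)L_{m+n}+\tfrac c{12}(m^3-m)\delta_{m+n,0}.
\]
For a smooth complex vector field $v=v(z)\partial_z=\sum v_nz^{n+1}\partial_z$ on $\T$, put $L(v)=\sum v_nL_n$. If $v$ is real, then $U(\exp v)=e^{L(v)}$ up to a phase. The operators $U(g)$ preserve the smooth vectors of $L_0$, and on these vectors
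\begin{equation}\label{eq:cov}
 U(g)L(v)U(g)^{-1}=L(g_*v)+\frac c{12}(v,Sg),\qquad
 (v,q):=\frac1{2\pi i}\oint_{\T}v\,q\,\dd z,
\end{equation}
where $S$ is the Schwarzian derivative \cite{GW85,FH05}. We use the letter $\Omega$ for the vacuum vectors of $U$, $V$ and $\pi$. Recall that $L_n\Omega=0$ for $n\ge-1$. A \emph{finite energy} vector is a finite sum of eigenvectors of $L_0$.

We use the following facts. For the first three, see \cite{GF93,Car04,HM79}.
\begin{itemize}
\item[(V1)] The algebras $\M(I)$ and $\M(I')$ commute, and $\Omega$ is cyclic and separating for $\M(I)$.
\item[(V2)] Let $R_t$ be the rotation by $t$. Then $U(R_t)\otimes V(R_{-t})=e^{itH}$ up to a phase, where $H\ge0$ has pure point spectrum and kernel $\mathbb C\Omega$.
\item[(V3)] On the M\"obius group, $\pi$ lifts to a unitary representation fixing $\Omega$. If $m_n$ leaves every compact set, then $\pi(m_n)$ converges weakly to the projection onto $\mathbb C\Omega$.
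\item[(V4)] For every admissible $h$ and every interval $I$, the restrictions of $U_{c,h}$ and $U_{c,0}$ to $\Diff_c(I)$ are equivalent \cite{Wei17}.
\end{itemize}
The groups $\Diff(\T)$ and $\Diff_c(I)$ are simple \cite{Thu74}. In particular, $\Diff(\T)$ is generated by its one-parameter subgroups, and also by the subgroups $\Diff_c(I)$.

\subsection{Conformal welding and matrix coefficients}

The \emph{welding maps} of $g\in\Diff(\T)$ are conformal maps $G$ of the unit disk $\mathbb D$ and $F$ of its exterior $\mathbb D^*$, onto the two sides of a smooth Jordan curve, such that $F\circ g=G$ on $\T$. They are smooth up to the boundary and unique up to a common M\"obius map. Let $I^L(g)\ge0$ be the Loewner energy of the curve. It vanishes at the identity. It is unchanged by inversion of $g$ and by composition with M\"obius maps on either side.

By \cite{Wan19}, $\pi I^L$ is the universal Liouville action, whose first variation is computed in \cite[Chapter~2, Theorem~3.8]{TT06}. After an application of Stokes' theorem, that formula says that if $\partial_tg_t=v_t\circ g_t$, then
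\begin{equation}\label{eq:var}
 \frac{\dd}{\dd t}I^L(g_t)=-4\operatorname{Re}\,(v_t,SF_t).
\end{equation}

Call a family of diffeomorphisms \emph{bounded} if its members and their inverses are bounded in every $C^n$. The Kraus--Nehari bound $|SF(z)|\le6(|z|^2-1)^{-2}$ shows that the $n$-th Laurent coefficient of $SF$ is $O(n^2)$. Hence $|(v,SF)|\le C\|v\|_{C^3}$ with an absolute constant. Integrating \eqref{eq:var} along the linear interpolation from the identity to $k$, and using inversion, we get
\begin{equation}\label{eq:lip}
 |I^L(k\circ g)-I^L(g)|+|I^L(g\circ k)-I^L(g)|=O(1),
\end{equation}
uniformly over all $g$ and over $k$ in a bounded family.

\begin{lem}\label{lem:coeff}
For every $g\in\Diff(\T)$ we have $|\ip{\Omega}{U(g)\Omega}|=e^{-cI^L(g)/48}$. Put
\[
 \widehat U(g)=U(g)/\ip{\Omega}{U(g)\Omega}.
\]
If $\eta$ has finite energy, then $\ip{\eta}{\widehat U(g)\Omega}$ is a polynomial in finitely many Laurent coefficients of $SF$ at $\infty$, and $\ip{\Omega}{\widehat U(g)\eta}$ is a polynomial in finitely many Taylor coefficients of $SG$ at $0$. The polynomials depend only on $\eta$ and $c$.
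\end{lem}

\begin{proof}
Normalize $F(z)=z+b_1z^{-1}+b_2z^{-2}+\cdots$. The $b_j$ are then polynomials in the coefficients of $SF$. For $n\ge-1$, let
\[
 v^{(n)}=\frac{F^{n+1}}{F'}\,\partial_z=\Big(z^{n+1}+\sum_{j<n}\beta_{nj}z^{j+1}\Big)\partial_z .
\]
This is the push-forward under $g$ of $(G^{n+1}/G')\partial_z$. The latter field is holomorphic in $\mathbb D$, so it annihilates $\Omega$ and pairs to zero with $SG$. Put $\zeta=U(g)\Omega$. By \eqref{eq:cov} and the chain rule $SG=(SF\circ g)g'^2+Sg$,
\begin{equation}\label{eq:ward}
 L(v^{(n)})\zeta=\tfrac c{12}(v^{(n)},SF)\,\zeta .
\end{equation}
For $n\ge1$ and an eigenvector $\eta$ of $L_0$, this gives
\[
 \ip{L_{-n}\eta}{\zeta}=\tfrac c{12}(v^{(n)},SF)\ip{\eta}{\zeta}-\sum_{j<n}\beta_{nj}\ip{L_{-j}\eta}{\zeta}.
\]
The sum is finite, and every vector paired with $\zeta$ on the right has lower energy than $L_{-n}\eta$. By induction, for each finite energy $\eta$ the coefficient $\ip{\eta}{\zeta}$ is $\ip{\Omega}{\zeta}$ times a polynomial in the $b_j$. Since $\zeta\ne0$, it follows that $\ip{\Omega}{\zeta}\ne0$. The welding maps of $g^{-1}$ are the reflections of $F$ and $G$ in $\T$. Applying what we have proved to $g^{-1}$ and taking complex conjugates gives the claim about $SG$.

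Next, we have $\ip{\Omega}{L(v)\zeta}=\frac c{12}(v,SF)\ip{\Omega}{\zeta}$ for every smooth $v$. Indeed, this holds for $v=v^{(n)}$ by \eqref{eq:ward}, both sides vanish if $v_j=0$ for all $j\ge2$, and these fields span a dense subspace. Comparing with \eqref{eq:var}, we see that $\log|\ip{\Omega}{U(g)\Omega}|+cI^L(g)/48$ is invariant under left multiplication by one-parameter subgroups. It is therefore zero.
\end{proof}

The operator $\widehat U(g)$ does not depend on a choice of phase, and $\widehat U(g)^*=\widehat U(g^{-1})$. We define $\widehat V(g)$ and $\widehat\pi(g)=\widehat U(g)\otimes\widehat V(g)$ in the same way. Lemma~\ref{lem:coeff} holds for $V$ with $\tilde c$ in place of $c$ and with the polynomials replaced by their complex conjugates.

\subsection{Lower bounds on the Loewner energy}

From now on we identify $\T$ with $\R\cup\{\infty\}$ by $z=(i-x)/(i+x)$. Then $G$ and $F$ are defined on the upper and lower half-planes $\HH$ and $\HH^*$, and the points $0$ and $\infty$ in Lemma~\ref{lem:coeff} become $i$ and $-i$. For $f\in\Diff_c(\R)$, with welding maps normalized to fix $\infty$, Wang's formula \cite{Wan19} (see also \cite{VW20}) reads
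\begin{equation}\label{eq:wang}
 I^L(f)=\frac1\pi\int_{\HH}\big|\nabla\log|G'|\big|^2+\frac1\pi\int_{\HH^*}\big|\nabla\log|F'|\big|^2 .
\end{equation}

All measures below are signed and compactly supported in $\R$, with bounded density. Such a measure is \emph{neutral} if its total mass is zero. Put
\[
 \E(\rho,\rho')=-\iint\log|x-y|\,\dd\rho(x)\,\dd\rho'(y),\qquad \E(\rho)=\E(\rho,\rho).
\]
For neutral $\rho$ we have $\E(\rho)=\frac12\int|\hat\rho(p)|^2|p|^{-1}\dd p\ge0$. Plancherel's theorem then gives $2\int u\,\dd\rho\le\frac1\pi\int_{\HH}|\nabla u|^2+\E(\rho)$ for harmonic $u$ that are smooth up to $\R$. We apply this to both terms of $\log f'=\log|G'|-\log|F'|\circ f$, where $f=f_2\circ f_1^{-1}$ and the measure is $f_{1*}\rho$. With \eqref{eq:wang}, we obtain
\begin{equation}\label{eq:dual}
 I^L(f_2\circ f_1^{-1})\ \ge\ 2\int\log\frac{f_2'}{f_1'}\,\dd\rho-\E(f_{1*}\rho)-\E(f_{2*}\rho)
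\end{equation}
for all $f_1,f_2\in\Diff_c(\R)$ and all neutral $\rho$.

We say that $f$ is \emph{regular} on a segment $B$ if $\sup_Bf'=O(\inf_Bf')$. We write $2B$ for the concentric segment of twice the length, and $[B]$ for the uniform probability measure on $B$. Implied constants in conclusions depend only on those in the hypotheses.

\begin{lem}\label{lem:test}
Let $f_1,f_2\in\Diff_c(\R)$. Let $\mathcal Z_1$ and $\mathcal Z_2$ each consist of at most two segments, and assume that all the doubles of these segments are pairwise disjoint. Suppose that $f_j$ is regular on $2Z$ whenever $Z\in\mathcal Z_i$ and $j\ne i$. For each $Z$, let $\rho_Z$ be a neutral measure on $Z$ of total variation $O(1)$, and put $\rho_i=\sum_{Z\in\mathcal Z_i}\rho_Z$. Then $I^L(f_2\circ f_1^{-1})\ge\Lambda_1+\Lambda_2-O(1)$, where
\[
 \Lambda_i=2\int\log f_i'\,\dd\rho_i-\E(f_{i*}\rho_i)-\sum_{Z\in\mathcal Z_i}\E(\rho_Z).
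\]
\end{lem}

\begin{proof}
Let $Z\in\mathcal Z_i$ and $j\ne i$. On $Z$, both $\log f_j'$ and the logarithm of the difference quotient of $f_j$ are constant up to $O(1)$. By neutrality,
\[
 \int\log f_j'\,\dd\rho_Z=O(1),\qquad \E(f_{j*}\rho_Z)=\E(\rho_Z)+O(1).
\]
The distance from $f_j(Z)$ to the complement of $f_j(2Z)$ is comparable to the length of $f_j(Z)$. So the logarithmic potential of the neutral measure $f_{j*}\rho_Z$ is $O(1)$ outside $f_j(2Z)$. Its mutual energy with $f_{j*}\rho_{Z'}$ is thus $O(1)$ for every other segment $Z'$. Now expand \eqref{eq:dual} with $\rho=\rho_2-\rho_1$.
\end{proof}

The energies will be evaluated as follows. If $f$ is regular on $B$ and $B'$, then
\begin{equation}\label{eq:diam}
 \E(f_*[B],f_*[B'])=-\log\operatorname{diam}\big(f(B)\cup f(B')\big)+O(1).
\end{equation}
This is because $\log(\operatorname{diam}/|x-y|)$ is nonnegative and has bounded average over a product of two segments. Now let $f$ be regular on $B_1,\dots,B_n$, with $n=O(1)$, and let $t_1\le\dots\le t_n$. Suppose that each $f(B_j)$ has length comparable to $t_j$ and lies within distance $O(t_j)$ of one common point. If $q_j=O(1)$ and $\sum q_j=0$, then \eqref{eq:diam} and summation by parts give
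\begin{equation}\label{eq:nested}
 \E\Big(f_*\sum_jq_j[B_j]\Big)=\sum_{j<n}(q_1+\dots+q_j)^2\log\frac{t_{j+1}}{t_j}+O(1).
\end{equation}

\section{Second moments of random insertions}\label{sec:moment}

In this section we construct diffeomorphisms that insert a macroscopic interval at a point. We then show that their normalized averages are bounded on the vacuum (Corollary~\ref{cor:moment}).

\subsection{Insertion families}

Fix $I_0=(-7,7)$ and $J_0=(-\frac12,\frac12)$. The parameter $\theta=(a,b,r)$ ranges over $\Theta=[-2,-1]\times[1,2]\times[0,1]$, which has Lebesgue measure one. Let $\eps>0$ be small and put $\ell=\log(1/\eps)$. All estimates are uniform in $\eps$ and $\theta$.

\begin{df}
An \emph{insertion family} is a family $g=g_{\eps,\theta}\in\Diff_c(I_0)$, continuous in $\theta$, such that $I^L(g)\le3\ell+O(1)$ and
\begin{equation}\label{eq:ins}
 g'(x)\asymp1+\frac{\eps^2}{(x-r)^2+\eps^4},\qquad
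 (g^{-1})'(y)\asymp\Big(1+\frac{\operatorname{dist}(y,\R\setminus(a,b))}{\eps}\Big)^{-2}
\end{equation}
for all real $x$ and $y$.
\end{df}

\begin{lem}\label{lem:exist}
There is an insertion family with $g(r+\eps^2u)=u$ for all $u\in J_0$.
\end{lem}

\begin{proof}
Define $y=\gamma(x)$ by
\begin{equation}\label{eq:gamma}
 y-\frac1y=x-\frac{\eps^2}x,\qquad \operatorname{sgn}y=\operatorname{sgn}x .
\end{equation}
Then $\gamma$ is an odd analytic diffeomorphism of $\R\cup\{\infty\}$, with $\gamma(\eps)=1$ and $\gamma'=(1+\eps^2/x^2)/(1+1/y^2)$. For $x\ge\eps$ we have $\gamma'\asymp1$. For $0<x\le\eps$, equation \eqref{eq:gamma} gives $1/y\asymp1+\eps^2/x$, so
\[
 \gamma'\asymp\Big(\frac{\eps y}x\Big)^2\asymp\frac{\eps^2}{(x+\eps^2)^2}\gtrsim1 .
\]
In the same range, it gives $\eps y/x=(1-y^2)/\eps+xy/\eps$, and hence $\eps y/x\asymp1+(1-y)/\eps$. Thus $\gamma$ satisfies \eqref{eq:ins} with $(a,b,r)=(-1,1,0)$.

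To find its energy, write $x=\tan(s/2)$, so that $x-1/x=-2\cot s$. The time $t$ flow of $v=\frac12\sin(2s)\partial_s$ multiplies $\cot s$ by $e^{-t}$. Therefore $x\mapsto\gamma(\eps x)$ is the flow at time $\ell$. We have $L(v)=\frac12(l_1-l_{-1})$, where
\[
 l_{\pm1}=L_{\pm2}/2,\qquad l_0=L_0/2+c/16
\]
satisfy the $\mathfrak{sl}_2$ relations. For this algebra $l_1\Omega=0$ and $l_0\Omega=\frac c{16}\Omega$, so the standard $\mathfrak{sl}_2$ formula gives $\ip{\Omega}{e^{t(l_1-l_{-1})}\Omega}=(\cosh t)^{-c/8}$. By Lemma~\ref{lem:coeff},
\[
 I^L(\gamma)=6\log\cosh(\ell/2)\le3\ell .
\]

Finally, set $g(x)=k(\gamma(x-r))$, where $k$ is a diffeomorphism satisfying
\[
 k(\gamma(\eps^2u))=u\ \ (u\in J_0),\qquad k(-1)=a,\quad k(1)=b,\qquad k(y)=r+\gamma^{-1}(y)\ \ (|y|\ge5).
\]
These conditions concern separated parts of the circle and are compatible with the cyclic order. By \eqref{eq:gamma}, the prescribed pieces converge smoothly to embeddings as $\eps\to0$. We can therefore choose $k$ in a bounded family and continuously in $\theta$. Such maps $k$ fix $\infty$ and so are uniformly bi-Lipschitz on $\R$, which gives \eqref{eq:ins}. The energy bound follows from \eqref{eq:lip}, and $g(x)=x$ for $|x|\ge6$.
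\end{proof}

\subsection{Estimates on the relative energy}

\begin{prop}\label{prop:energy}
Let $g_1,g_2$ be members of an insertion family, with the same $\eps$ and with parameters $(a_i,b_i,r_i)$. Then
\begin{align}
 I^L(g_2^{-1}\circ g_1)&\ge3\log\frac{|a_1-a_2|}{\eps}+3\log\frac{|b_1-b_2|}{\eps}-O(1),\label{eq:out}\\
 I^L(g_2\circ g_1^{-1})&\ge3\log\frac{|r_1-r_2|}{\eps^2}-O(1).\label{eq:in}
\end{align}
\end{prop}

In both proofs we omit additive errors $O(1)$.

\begin{proof}[Proof of \eqref{eq:out}]
We use Lemma~\ref{lem:test} with $f_i=g_i^{-1}$. Let $\delta=|a_1-a_2|/10$. If $\delta<\eps$, we put $\alpha=0$ and place no charge near $a_1$ or $a_2$. Otherwise we put $\alpha=\log(\delta/\eps)$ and include in $\mathcal Z_i$ the segment $Z=a_i+[-2\delta,2\delta]$, with
\[
 \rho_Z=-\tfrac34[B_1]+\tfrac12[B_2]+\tfrac14[B_3].
\]
Here $B_1=a_i+[\delta,2\delta]$, $B_2=a_i+[-\eps,\eps]$ and $B_3=a_i-[\delta,2\delta]$. We make the mirror image construction at $b_i$, using $|b_1-b_2|$, and call the resulting number $\beta$. The doubles of the segments are disjoint, and the regularity hypothesis follows from \eqref{eq:ins}.

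By \eqref{eq:ins}, $\log f_i'$ equals $-2\alpha$ on $B_1$ and $0$ on $B_2$ and $B_3$. The images of $B_1,B_2,B_3$ under $f_i$ have lengths comparable to $\eps e^{-\alpha}$, $\eps$ and $\eps e^{\alpha}$. Each lies within a bounded multiple of its length from $f_i(0)$. Hence \eqref{eq:nested} gives
\[
 2\int\log f_i'\,\dd\rho_Z=3\alpha,\qquad
 \E(f_{i*}\rho_Z)=\tfrac9{16}\alpha+\tfrac1{16}\alpha,\qquad
 \E(\rho_Z)=\tfrac14\alpha .
\]
The same formulas hold at $b_i$ with $\beta$ in place of $\alpha$. Since $\E(\rho+\rho')\le2\E(\rho)+2\E(\rho')$ for neutral measures, $\E(f_{i*}\rho_i)\le\frac54(\alpha+\beta)$. Thus
\[
 \Lambda_i\ge\big(3-\tfrac54-\tfrac14\big)(\alpha+\beta)=\tfrac32(\alpha+\beta),
\]
and the sum over $i=1,2$ gives \eqref{eq:out}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:in}]
Let $\delta=|r_1-r_2|/10$ and $\tau=\log(\delta/\eps^2)$. Since $I^L\ge0$, we may assume that $\tau\ge0$. We use Lemma~\ref{lem:test} with $f_i=g_i$ and $\mathcal Z_i=\{r_i+[-2\delta,2\delta]\}$. Its hypotheses hold by \eqref{eq:ins}, and it suffices to find charges with $\Lambda_i\ge\frac32\tau$.

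Put $B_0=r_i+[-\eps^2,\eps^2]$ and $B_t^\pm=r_i\pm[t,2t]$. The image $g_i(B_0)$ has length comparable to $1$. The image $g_i(B_t^\pm)$ has length comparable to $\eps^2/t$ for $\eps^2\le t\le\eps$, and to $t$ for $\eps\le t\le1$. Each of these images lies within a bounded multiple of its length from $g_i(r_i\pm\eps)$. We take $\rho_i=\rho^++\rho^-$, where $\rho^\pm$ is a neutral combination of $[B_0]$ and the $[B_t^\pm]$. By \eqref{eq:diam}, the mutual energy of $g_{i*}\rho^+$ and $g_{i*}\rho^-$ is bounded, because all the diameters involved are comparable to $1$.

Suppose first that $\delta\le\eps$, and take $\rho^\pm=\frac12[B_0]-\frac12[B_\delta^\pm]$. The function $\log g_i'$ equals $2\ell$ on $B_0$ and $2\ell-2\tau$ on $B_\delta^\pm$. With \eqref{eq:nested}, we find
\[
 2\int\log g_i'\,\dd\rho_i=4\tau,\qquad \E(g_{i*}\rho^\pm)=\tfrac14\tau,\qquad \E(\rho_i)=\tau .
\]
So $\Lambda_i=\frac52\tau$.

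Suppose next that $\delta>\eps$. Put $\sigma=\log(\delta/\eps)\in[0,\ell]$, so that $\tau=\ell+\sigma$, and take
\[
 \rho^\pm=\tfrac34[B_0]-\tfrac12[B_\eps^\pm]-\tfrac14[B_\delta^\pm].
\]
Now $\log g_i'$ equals $2\ell$ on $B_0$ and $0$ on the other segments, and
\[
 2\int\log g_i'\,\dd\rho_i=6\ell,\qquad
 \E(g_{i*}\rho^\pm)=\tfrac14\sigma+\tfrac9{16}(\ell-\sigma),\qquad
 \E(\rho_i)=\tfrac94\ell+\tfrac14\sigma .
\]
So $\Lambda_i=\frac{21}8\ell+\frac38\sigma\ge\frac32(\ell+\sigma)$.
\end{proof}

\begin{cor}\label{cor:moment}
Suppose that $c+\tilde c<16$. Let $g$ and $\tilde g$ be insertion families, and let $w_\eps$ be uniformly bounded measurable functions on $\Theta$. Then
\[
 X_\eps=\int_\Theta w_\eps(\theta)\,\widehat U(g_{\eps,\theta})\otimes\widehat V(\tilde g_{\eps,\theta})\,\dd\theta
\]
satisfies $\|X_\eps\Omega\|+\|X_\eps^*\Omega\|=O(1)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:coeff}, the bound $I^L(g_i)\le3\ell+O(1)$ and \eqref{eq:out},
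\[
 |\ip{\widehat U(g_2)\Omega}{\widehat U(g_1)\Omega}|
 =e^{\frac c{48}(I^L(g_1)+I^L(g_2)-I^L(g_2^{-1}\circ g_1))}
 \lesssim\big(|a_1-a_2|\,|b_1-b_2|\big)^{-c/16}.
\]
In the same way, \eqref{eq:in} gives $|\ip{\widehat U(g_2)^*\Omega}{\widehat U(g_1)^*\Omega}|\lesssim|r_1-r_2|^{-c/16}$. The same bounds hold for $\widehat V$ and $\tilde g$, with $\tilde c$ in place of $c$. The products are integrable on $\Theta\times\Theta$.
\end{proof}

\section{Irreducibility of the tensor products}\label{sec:proof}

In this section we first prove Propositions~\ref{prop:vector} and~\ref{prop:01}, and with them Theorem~\ref{thm:local}. We then deduce Theorem~\ref{thm:main} and its corollaries.

\subsection{Separation of the two factors}\label{sec:separation}

\begin{proof}[Proof of Proposition~\ref{prop:vector}]
Fix a sequence $\eps\to0$ and a free ultrafilter on it, along which all limits are taken. Let $g$ be the family of Lemma~\ref{lem:exist}, and put
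\[
 Y_\eps=\int_\Theta\widehat\pi(g_{\eps,\theta})\,\dd\theta\ \in\ \N(I_0).
\]
By Corollary~\ref{cor:moment}, $Y_\eps\Omega$ has a weak limit $\xi$. It is nonzero because $\ip{\Omega}{Y_\eps\Omega}=1$. Fix $A\in\N(I_0)'$ and $\phi\in\Diff_c(J_0)$, and let $x=U(\phi)\otimes1$. We will show that
\begin{equation}\label{eq:goal}
 \ip{\Omega}{[A,x]\xi}=0 .
\end{equation}

\emph{Step 1: a family of deformations.}
Extend $\phi$ to a smooth diffeomorphism of the closed upper half-plane that is the identity outside a compact set. Let $\mu$ be the Beltrami coefficient of the inverse of this extension, and fix $\lambda_0>1$ with $\lambda_0\|\mu\|_\infty<1$. For $|\lambda|\le\lambda_0$, let $\phi_\lambda$ be the quasiconformal self-map of $\HH$ whose inverse has coefficient $\lambda\mu$. It is conformal near $\infty$ by reflection, and we normalize it by $\phi_\lambda(z)=z+O(1/z)$. Then $\phi_0$ is the identity and $\phi_1=\phi$.

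Normalized solutions of the Beltrami equation depend continuously on the coefficient in the $C^\infty$ topology up to the boundary \cite{ES70}. So the boundary values of the $\phi_\lambda$ form a bounded family, and all estimates below are uniform in $\lambda$.

Let $m(z)=r+\eps^2z$ and $\Phi_\lambda=m\circ\phi_\lambda\circ m^{-1}$. On $\R$, the map $\Phi_\lambda$ is uniformly bi-Lipschitz and moves points by $O(\eps^2)$. For $|z-r|\ge\frac14$, it is conformal and equals $z+O(\eps^4/|z-r|)$. Choose $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and set
\[
 \Psi_\lambda(t)=t+\chi(t-r)\big(\Phi_\lambda(t)-t\big),\qquad g^\lambda=g\circ\Psi_\lambda\in\Diff_c(I_0).
\]
Then $\Psi_\lambda=\Phi_\lambda\circ k_\lambda$, where $k_\lambda$ tends to the identity in $C^\infty(\T)$ as $\eps\to0$. The maps $g^\lambda$ inherit \eqref{eq:ins} from $g$. By \eqref{eq:lip} and M\"obius invariance,
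\[
 I^L(g^\lambda)=I^L(g\circ m\circ\phi_\lambda\circ m^{-1}\circ k_\lambda)=I^L(g)+O(1).
\]
Thus $g^\lambda$ is an insertion family. We have $g^0=g$. We also have $g^1=\phi\circ g$, because $g\circ m$ is the identity on $J_0$.

\emph{Step 2: the welding maps of $g^\lambda$.}
Denote these maps by $G^\lambda$ and $F^\lambda$. We claim that each Taylor coefficient of $SG^\lambda$ at $i$, and of $SF^\lambda$ at $-i$, differs by a uniform $o(1)$ from a uniformly bounded holomorphic function of $\lambda$.

Let $G$ and $F$ be the welding maps of $g$. Let $W_\lambda$ be the quasiconformal map of the sphere, fixing three given points, that is conformal on $F(\HH^*)$ and for which $W_\lambda\circ G$ has Beltrami coefficient $\lambda\,\mu\circ m^{-1}$. The coefficient of $W_\lambda$ is linear in $\lambda$, so $W_\lambda$ depends holomorphically on $\lambda$ \cite{AB60}. The map $W_\lambda\circ F$ is univalent on $\HH^*$, and for small $\eps$ the map $W_\lambda\circ G$ is univalent on $\{\operatorname{Im}z>\frac12\}$. The Taylor coefficients of their Schwarzians are therefore holomorphic in $\lambda$, and they are uniformly bounded by the Kraus--Nehari inequality.

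Since $\Phi_\lambda^{-1}$ has the same Beltrami coefficient as $W_\lambda\circ G$, the welding maps of $g\circ\Phi_\lambda$ are $W_\lambda\circ G\circ\Phi_\lambda$ and $W_\lambda\circ F$. On $\{\operatorname{Im}z>\frac12\}$, the map $\Phi_\lambda$ is conformal and tends to the identity, so it changes the Taylor coefficients by $o(1)$.

It remains to account for $k_\lambda$. It has a quasiconformal extension to $\HH$ that tends to the identity and has dilatation $1+o(1)$. To obtain $G^\lambda$ and $F^\lambda$, we precompose the first welding map of $g\circ\Phi_\lambda$ with this extension, and postcompose both with a quasiconformal map of the sphere of dilatation $1+o(1)$. By compactness of normalized univalent maps and of normalized quasiconformal maps, the Schwarzians again change by $o(1)$ on compact sets. This proves the claim.

\emph{Step 3: polarization.}
Put $w_\eps(\theta)=\ip{\Omega}{U(\phi)\widehat U(g)\Omega}$. It is uniformly bounded, by Lemma~\ref{lem:coeff} and \eqref{eq:lip}. For $|\lambda|,|\nu|<\lambda_0$, define
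\[
 X_\eps(\lambda,\nu)=\int_\Theta w_\eps(\theta)\,\widehat U(g^\lambda)\otimes\widehat V(g^\nu)\,\dd\theta .
\]
Suppose that $\eta$ is a tensor product of finite energy vectors. By Lemma~\ref{lem:coeff}, Step~2 and Montel's theorem, the limits
\[
 \lim\ip{\eta}{X_\eps(\lambda,\nu)\Omega}\qquad\text{and}\qquad\lim\ip{\Omega}{X_\eps(\lambda,\nu)\eta}
\]
are holomorphic in $(\lambda,\bar\nu)$. By Corollary~\ref{cor:moment}, both limits are $O(\|\eta\|)$ for arbitrary $\eta$, uniformly in $\lambda$ and $\nu$. They are therefore holomorphic for every $\eta$. Taking $\eta=A^*\Omega$ in the first and $\eta=A\Omega$ in the second, we see that
\[
 D(\lambda,\nu)=\lim\ip{\Omega}{[A,X_\eps(\lambda,\nu)]\Omega}
\]
is holomorphic in $(\lambda,\bar\nu)$. It vanishes for $\nu=\lambda$, because $X_\eps(\lambda,\lambda)\in\N(I_0)$. A power series in $\lambda$ and $\bar\lambda$ that vanishes identically has zero coefficients, so $D=0$.

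The weight $w_\eps$ was chosen so that $X_\eps(1,0)=xY_\eps$. Since $A$ commutes with $Y_\eps$, the identity $D(1,0)=0$ is \eqref{eq:goal}.

\emph{Step 4: conclusion.}
Every $y\in\M(I_0')$ commutes with $x$ and with $\N(I_0)$. Replacing $A$ by $y^*A$ in \eqref{eq:goal} gives $\ip{y\Omega}{[A,x]\xi}=0$, so $[A,x]\xi=0$ by (V1). Then also $[A,\pi(k)x]\xi=0$ for all $k\in\Diff_c(J_0)$. As $k$ and $\phi$ vary, the operators $\pi(k)x$ span a weakly dense subalgebra of $\M(J_0)$. This proves the proposition with $J=J_0$ and $I=I_0$.
\end{proof}

\subsection{A zero--one law}

For intervals $J\Subset I$, let $e(J,I)$ be the orthogonal projection onto the closed subspace
\[
 \{\xi:[A,x]\xi=0\text{ for all }A\in\N(I)',\ x\in\M(J)\}.
\]
We have $[A,x]A'=[AA',x]-A[A',x]$ and $[A,x]x'=[A,xx']-x[A,x']$. So the subspace is invariant under both $\N(I)'$ and $\M(J)$. This gives the first property below, and the other two follow from the definition.
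\begin{itemize}
\item[(P1)] The projection $e(J,I)$ lies in $\N(I)$. It commutes with $\M(J)$ and with $\M(I')$.
\item[(P2)] For all $k\in\Diff(\T)$, we have $\pi(k)e(J,I)\pi(k)^*=e(kJ,kI)$.
\item[(P3)] If $J\subset J^+\Subset I^-\subset I$, then $e(J^+,I^-)\le e(J,I)$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:01}]
The group $\Diff(\T)$ acts transitively on pairs $J\Subset I$. By the hypothesis and (P2), every $e(J,I)$ is nonzero. Fix one pair and put $E=1-e(J,I)$. We will show that $E=0$.

Let $K_1$ and $K_2$ be intervals, one in each component of $I\setminus\overline J$. Choose $J_i\Subset K_i$ and put $p_i=e(J_i,K_i)\in\N(K_i)$. By (P2), $E$ belongs to $\N(K_i)'$. Thus $E$, $p_1$ and $p_2$ commute, and
\[
 P=Ep_1p_2
\]
is a projection in $\M(I)$. For $x\in\M(J_1)$, we have $[E,x]p_1=0$ by the definition of $p_1$, and $x$ commutes with $p_1$ and $p_2$. So $P$ commutes with $\M(J_1)$. In the same way, it commutes with $\M(J_2)$.

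Now choose $J\subset J^+\Subset I^-\subset I$ so that each of $J^+$ and $I^-$ has one endpoint in $J_1$ and the other in $J_2$. The projection $P'=e(J^+,I^-)$ is nonzero, and $PP'=0$ by (P3). It commutes with $\M(J^+)$ and $\M((I^-)')$.

The open sets $J_1\cup J_2$ and $J^+\cup(I^-)'$ cover the circle. By a partition of unity, every small rotation is a product $k\circ k'$, with $k$ supported in the first set and $k'$ in the second. By (V2), for small $t$ we can therefore write $e^{itH}=uu'$, where $u$ commutes with $P$ and $u'$ commutes with $P'$. Hence
\[
 Pe^{itH}P'=uPP'u'=0
\]
for small $t$. Since $H\ge0$, the left side is the boundary value of a bounded holomorphic function on the upper half-plane, and so it vanishes for all $t$. Averaging in $t$ replaces $e^{itH}$ by the projection onto $\mathbb C\Omega$. It follows that $P\Omega=0$ or $P'\Omega=0$. As $\Omega$ is separating and $P'\ne0$, we conclude that
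\begin{equation}\label{eq:Epp}
 Ep_1p_2=0 .
\end{equation}

Choose M\"obius maps $m_n$ that leave every compact set and satisfy $m_nK_1\subset K_1$. By (P2), the identity \eqref{eq:Epp} also holds with $p_1$ replaced by $p_{1,n}=\pi(m_n)p_1\pi(m_n)^*$. For $y,y'\in\M(K_1')$, (V1) and (V3) give
\[
 \ip{y\Omega}{p_{1,n}y'\Omega}=\ip{y'^*y\Omega}{\pi(m_n)p_1\Omega}\longrightarrow\ip{y\Omega}{y'\Omega}\,\|p_1\Omega\|^2 .
\]
So $p_{1,n}$ converges weakly to the positive scalar $\|p_1\Omega\|^2$, and $Ep_2=0$. The same argument in $K_2$ gives $E=0$.

We have shown that $\N(I)'$ commutes with $\M(J)$ for every $J\Subset I$. These algebras generate $\M(I)$, so $\M(I)\subset\N(I)$. The reverse inclusion is clear.
\end{proof}

\subsection{Irreducibility and inequivalence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$ commute with \eqref{eq:pi}. By (V4) and Theorem~\ref{thm:local}, it commutes with $U_{c,h}(g)\otimes1$ and $1\otimes\overline{U_{\tilde c,\tilde h}(g)}$ whenever $g$ is supported in an interval, and hence for all $g$. Both factors are irreducible, so $A$ is a scalar.

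Now suppose that a unitary $W$ gives an equivalence between two such products, with parameters $(c_j,h_j,\tilde c_j,\tilde h_j)$ for $j=1,2$. Put $C_j=c_j+\tilde c_j$, and label them so that $C_1\le C_2$. Then $C_1<16$. Equivalent projective representations define the same central extension, so $c_1-\tilde c_1=c_2-\tilde c_2$.

Suppose that $C_1<C_2$, and choose $C$ with $C_1<C<\min(C_2,16)$. Let $\pi_1$ and $\pi_2$ be the corresponding products of vacuum representations. By (V4), there is a unitary $A$ that intertwines them up to phases on $\Diff_c(I_0)$. Take $Y_\eps$ and $\xi$ from Section~\ref{sec:separation}, for $\pi_1$. The operator $Y_\eps'=AY_\eps A^*$ is an average of the $\pi_2(g_{\eps,\theta})$ with coefficients of size $O(\eps^{-C_1/16})$. By Lemma~\ref{lem:coeff}, the inequality $I^L\ge0$ and \eqref{eq:in},
\[
 \|Y_\eps'^*\Omega\|^2\lesssim\eps^{-C_1/8}\iint e^{-CI^L(g_2\circ g_1^{-1})/48}\,\dd\theta_1\dd\theta_2
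 \lesssim\eps^{(C-C_1)/8}\iint\frac{\dd r_1\dd r_2}{|r_1-r_2|^{C/16}}\longrightarrow0 .
\]
For $y$ in the algebra $\M(I_0')$ of $\pi_2$, we get
\[
 \ip{y\Omega}{A\xi}=\lim\ip{yY_\eps'^*\Omega}{A\Omega}=0 .
\]
By (V1), $A\xi=0$, which is impossible. Therefore $C_1=C_2$, and so $c_1=c_2$ and $\tilde c_1=\tilde c_2$.

For each interval $I$, (V4) now turns $W$ into a unitary on the vacuum space that commutes with $\pi(\Diff_c(I))$ up to phases. The phases form a character of the simple group $\Diff_c(I)$, so they are trivial. By Theorem~\ref{thm:local}, this unitary commutes with $\M(I)$. Hence $W$ intertwines $U_{c_1,h_1}(g)\otimes1$ and $U_{c_1,h_2}(g)\otimes1$ up to phases, first for $g$ supported in an interval and then for all $g$. The irreducible representations $U_{c_1,h_1}$ and $U_{c_1,h_2}$ are thus equivalent, and $h_1=h_2$. In the same way, $\tilde h_1=\tilde h_2$.
\end{proof}

\subsection{Interfaces and the log-correlated field}

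\begin{proof}[Proof of Corollary~\ref{cor:interface}]
Consider the block of a bounded conformal operator between two summands. The summands are irreducible, so by Schur's lemma the block is zero or a multiple of a unitary equivalence. In the second case the two summands have the same parameters, by Theorem~\ref{thm:main}, and the block is a scalar. In both cases it intertwines each factor separately.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lgf}]
The law of $\Gamma\circ g+f$ modulo constants is equivalent to $\mathbb P$ whenever $g$ is a Weil--Petersson homeomorphism and $f\in H^{1/2}(\T)$ \cite[Section~3.2]{FS25}. For smooth $g$ this goes back to Neretin, see \cite{Ner96}. So the Koopman operators $\kappa(g)$ are defined. We identify them by the usual free field construction.

For real smooth $f$, let $q(f)$ be multiplication by $\frac1{2\pi}\int f\,\dd\Gamma$, and let $e^{itp(f)}$ be the Koopman operator of the shift $\Gamma\mapsto\Gamma+tf$. Put $J^\pm=\frac12q\pm p$. The canonical commutation relations give
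\[
 [J^\pm(f_1),J^\pm(f_2)]=\pm\frac i{2\pi}\int f_1\,\dd f_2,\qquad [J^+(f_1),J^-(f_2)]=0 .
\]
In the state given by the constant function, $J^+$ and $J^-$ are independent and Gaussian, with variance $\sum_{n>0}n|\hat f_n|^2$. Complex conjugation exchanges them, and together they act irreducibly. Thus $L^2(\mathbb P)=\mathcal F\otimes\overline{\mathcal F}$, where $\mathcal F$ is the vacuum Fock space of a current with $[J_m,J_n]=m\delta_{m+n,0}$. From \eqref{eq:action},
\begin{equation}\label{eq:current}
 \kappa(g)J^\pm(f)\kappa(g)^{-1}=J^\pm(f\circ g^{-1})+\frac Q{4\pi}\int f\,\dd\log|g'| .
\end{equation}

On $\mathcal F$, for real $\beta\ne0$, the operators
\[
 L_n=\tfrac12\sum_j{:}J_{n-j}J_j{:}+i\beta nJ_n+\tfrac12\beta^2\delta_{n,0}
\]
generate the irreducible representation $U_{c,h}$ with $c=1+12\beta^2$ and $h=\beta^2/2$ \cite{KR87,Wei17}. Take $|\beta|=|Q|/2$, with the appropriate sign. Then $[L_n,J_j]=-jJ_{n+j}+i\beta n^2\delta_{n+j,0}$ is the infinitesimal form of \eqref{eq:current}. So $\kappa(g)$ and $U_{c,h}(g)\otimes\overline{U_{c,h}(g)}$ act in the same way on the currents, and they agree up to a phase. Here $2c=2+6Q^2$, which is less than $16$ when $Q^2<7/3$. Theorem~\ref{thm:main} applies.
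\end{proof}

\begin{thebibliography}{DFMS87}
\small
\bibitem[AB60]{AB60} L.~Ahlfors and L.~Bers. Riemann's mapping theorem for variable metrics. \emph{Ann. of Math.} 72, 1960.
\bibitem[BB08]{BB08} C.~Bachas and I.~Brunner. Fusion of conformal interfaces. \emph{J. High Energy Phys.}, 2008. arXiv:0712.0076.
\bibitem[BM11]{BM11} U.~Bader and R.~Muchnik. Boundary unitary representations: irreducibility and rigidity. \emph{J. Mod. Dyn.} 5, 2011.
\bibitem[Bor67]{Bor67} H.-J. Borchers. A remark on a theorem of B.~Misra. \emph{Comm. Math. Phys.} 4, 1967.
\bibitem[Car04]{Car04} S.~Carpi. On the representation theory of Virasoro nets. \emph{Comm. Math. Phys.} 244, 2004.
\bibitem[DFMS87]{DFMS87} L.~Dixon, D.~Friedan, E.~Martinec, and S.~Shenker. The conformal field theory of orbifolds. \emph{Nuclear Phys. B} 282, 1987.
\bibitem[ES70]{ES70} C.~J. Earle and A.~Schatz. Teichm\"uller theory for surfaces with boundary. \emph{J. Differential Geom.} 4, 1970.
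\bibitem[FS25]{FS25} S.~Fan and J.~Sung. Quasi-invariance for SLE welding measures. arXiv preprint, 2025.
\bibitem[FH05]{FH05} C.~J. Fewster and S.~Hollands. Quantum energy inequalities in two-dimensional conformal field theory. \emph{Rev. Math. Phys.} 17, 2005.
\bibitem[GF93]{GF93} F.~Gabbiani and J.~Fr\"ohlich. Operator algebras and conformal field theory. \emph{Comm. Math. Phys.} 155, 1993.
\bibitem[GK20]{GK20} K.~Gaw\k{e}dzki and K.~K. Kozlowski. Full counting statistics of energy transfers in inhomogeneous nonequilibrium states of (1+1)D CFT. \emph{Comm. Math. Phys.} 377, 2020.
\bibitem[GW85]{GW85} R.~Goodman and N.~R. Wallach. Projective unitary positive-energy representations of $\Diff(S^1)$. \emph{J. Funct. Anal.} 63, 1985.
\bibitem[HM79]{HM79} R.~Howe and C.~C. Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32, 1979.
\bibitem[KR87]{KR87} V.~G. Kac and A.~K. Raina. \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}. World Scientific, 1987.
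\bibitem[Kah85]{Kah85} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.
\bibitem[KY88]{KY88} A.~A. Kirillov and D.~V. Yuriev. Representations of the Virasoro algebra by the orbit method. \emph{J. Geom. Phys.} 5, 1988.
\bibitem[Ner87]{Ner87} Yu.~A. Neretin. Almost invariant structures and constructions of unitary representations of the group of diffeomorphisms of the circle. \emph{Dokl. Akad. Nauk SSSR} 294, 1987.
\bibitem[Ner96]{Ner96} Yu.~A. Neretin. \emph{Categories of symmetries and infinite-dimensional groups}. Oxford University Press, 1996.
\bibitem[Ner15]{Ner15} Yu.~A. Neretin. The subgroup $\mathrm{PSL}_2(\R)$ is spherical in the group of diffeomorphisms of the circle. arXiv:1501.05820.
\bibitem[Ner16]{Ner16} Yu.~A. Neretin. The group of diffeomorphisms of the circle: reproducing kernels and analogs of spherical functions. arXiv:1601.02148.
\bibitem[Ols90]{Ols90} G.~I. Olshanski. Unitary representations of infinite-dimensional pairs $(G,K)$ and the formalism of R.~Howe. In \emph{Representation of Lie groups and related topics}. Gordon and Breach, 1990.
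\bibitem[Pic97]{Pic97} D.~Pickrell. On invariant measures for the group of diffeomorphisms of the circle. arXiv:funct-an/9612009.
\bibitem[Rep78]{Rep78} J.~Repka. Tensor products of unitary representations of $\mathrm{SL}_2(\R)$. \emph{Amer. J. Math.} 100, 1978.
\bibitem[TT06]{TT06} L.~A. Takhtajan and L.-P. Teo. Weil--Petersson metric on the universal Teichm\"uller space. \emph{Mem. Amer. Math. Soc.} 183, 2006.
\bibitem[Thu74]{Thu74} W.~Thurston. Foliations and groups of diffeomorphisms. \emph{Bull. Amer. Math. Soc.} 80, 1974.
\bibitem[VW20]{VW20} F.~Viklund and Y.~Wang. Interplay between Loewner and Dirichlet energies via conformal welding and flow-lines. \emph{Geom. Funct. Anal.} 30, 2020.
\bibitem[Wan19]{Wan19} Y.~Wang. Equivalent descriptions of the Loewner energy. \emph{Invent. Math.} 218, 2019.
\bibitem[Wei17]{Wei17} M.~Weiner. Local equivalence of representations of $\Diff^+(S^1)$ corresponding to different highest weights. \emph{Comm. Math. Phys.} 352, 2017.
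\end{thebibliography}

\end{document}
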